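# A counterexample to Barnette's conjecture on splitting cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct simplicial triangulations of closed orientable surfaces of arbitrarily large genus in which every separating cycle bounds a disc. This disproves Barnette's 1982 conjecture that every triangulation of a surface of genus at least two has a noncontractible separating cycle. It also disproves the 1993 conjecture of Zha and Zhao that face-width three suffices for such a cycle.

## 1. Introduction

Dufourd's discrete Jordan curve theorem [5] says that breaking a planar map along a ring of faces, that is, along a cycle of the dual graph, disconnects it. On a surface of genus at least two, some simple closed curves separate without bounding a disc. The basic question in higher genus is whether a discrete surface must contain such a curve.

A *cycle* has no repeated vertex. It is *splitting* if it is separating and noncontractible. Triangulations are simplicial. The *face-width* of a map is the least number of points in which a noncontractible closed curve meets its graph.

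**Conjecture** (Barnette, 1982; see [12, p. 166]). *Every triangulation of a surface of genus at least 2 has a splitting cycle.*

This is unrelated to Barnette's conjecture on Hamiltonian cycles. Zha and Zhao [16] conjectured the same conclusion for all maps of face-width at least 3, a class that includes all triangulations. The best previous results were the following.

- Face-width 6 suffices on orientable surfaces, and face-width 5 on nonorientable ones (Zha and Zhao [16]).
- Face-width 3 suffices on the Klein bottle (Robertson and Thomas [13]), and face-width 4 on the double torus (Ellingham and Zha [6]).
- Barnette's conjecture holds for the double torus (Jennings [10]; Sulanke [14]) and for nonorientable genus at most 4 [14].
- Despré and Lazarus [4] verified it for an infinite family of embeddings of complete graphs. They also showed by computer that the genera of the two sides cannot always be prescribed.

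We show that both conjectures are false.

**Theorem 1.** *There are triangulations of closed connected orientable surfaces of arbitrarily large genus in which every separating cycle bounds a disc.*

This also proves the conjecture of [4] that, for every $c>0$, there are triangulations of arbitrarily large genus $g$ with no splitting cycle whose two sides both have genus greater than $cg$.

We prove a stronger statement. Call a red/blue colouring of the triangles *unpinched* if the red triangles around each vertex form a cyclic interval, possibly empty or everything. Each colour class is then a subsurface. A separating cycle gives an unpinched colouring in which each class is connected and has one boundary component. Theorem 1 therefore follows from the next result.

**Theorem 2.** *There are triangulations $T$ of closed connected orientable surfaces of arbitrarily large genus such that, in every unpinched colouring of $T$, all components of one of the two colours have genus zero.*

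**Outline.** The triangulation has a bounded number of special vertices, called hubs, each adjacent to almost all other vertices. A colour class contains just one fan at each hub. The triangle across an outer edge of such a fan typically has its third vertex further along the same hub's link. So if the class branches off a long fan, it must also contain a large sector around that third vertex. This sets off a chain reaction, which we show can occur in at most one colour. In the other colour the fans branch only near their ends, and negative curvature prevents them from forming a handle.

Sections 2–4 construct $T$, and Sections 5–6 prove Theorem 2. The one deep external ingredient is Wise's quasiconvex hierarchy theorem.

## 2. The local model

Let
$$J=\mathbb Z_3\ \sqcup\ \bigl(\mathbb Z_3\times\{+,-,0\}\times\{1,2,3,4\}\bigr),\qquad t=|J|=39 .$$
The elements of $\mathbb Z_3\subset J$ are *side* indices. The others are *auxiliary*.

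Consider finite sets of *points*, *lines* and *tiles*, with the points divided into three *kinds* $Y_i$, $i\in\mathbb Z_3$. Each tile $\tau$ has points $y_i(\tau)\in Y_i$ and lines $\ell_j(\tau)$, $j\in J$. We require that, for all $i$ and $j$, the map $\tau\mapsto(y_i(\tau),\ell_j(\tau))$ is a bijection onto $Y_i\times\{\text{lines}\}$. Define the following multigraphs.

- $A$ has an edge $(\tau,j)$ from each tile $\tau$ to each $\ell_j(\tau)$.
- $G$ joins each tile to its three points.
- For $y\in Y_i$, the graph $\Lambda_y\subset A$ consists of the edges at tiles containing $y$. Its *rim* consists of the edges $(\tau,j)$ with $j\in\mathbb Z_3\setminus\{i\}$.
- For a line $\ell$, the graph $H_\ell$ joins each pair $(\tau,j)$ with $\ell_j(\tau)=\ell$ to the three points of $\tau$. Its *rim* consists of the edges from $(\tau,j)$ to $y_i(\tau)$ with $j\in\mathbb Z_3\setminus\{i\}$.

Rims are 2-regular. We call the structure a *frame* if every rim is a single cycle. One tile, one line and three points form a frame.

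We use voltage lifts [7]. Given a prime $P$ and voltages $\alpha(\tau,j)\in\mathbb Z_P$, the *line lift* has the same points, tiles $(\tau,x)$ and lines $(\ell,x)$ for $x\in\mathbb Z_P$, and
$$y_i(\tau,x)=y_i(\tau),\qquad \ell_j(\tau,x)=(\ell_j(\tau),\,x+\alpha(\tau,j)).$$
It replaces $A$ and each $\Lambda_y$ by covering graphs, and preserves the graphs $H_\ell$ up to isomorphism. It is a frame if the rim of every $\Lambda_y$ has nonzero total voltage. Symmetrically, voltages on $G$ define a *point lift*, which covers $G$ and the $H_\ell$ and preserves the $\Lambda_y$.

If the voltages are distinct powers of 2 and $P$ is large, every cycle has nonzero voltage. Rims then stay connected and the girth strictly increases. Starting from the one-tile frame, apply such line lifts until $A$ has girth at least 50. Each $H_\ell$ is now a subgraph of $G$. Next apply such point lifts until $G$ has girth at least 50. We obtain a frame $B_0$ satisfying:

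**(F)** *All $\Lambda_y$ and $H_\ell$ have girth at least 50, and two tiles share at most one point.*

Our local model $B$ is one more line lift of $B_0$. Write $q$ for its number of points and $k$ for its number of lines.

The rim of $\Lambda_y$ in $B$ passes through all $2k$ vertices of $\Lambda_y$. Place them in this order, equally spaced, on $\mathbb R/\mathbb Z$. This gives every line, and every tile containing $y$, an *angle* at $y$. The *displacement* at $y$ of a path in $\Lambda_y$ is the angle of its end minus the angle of its start.

**Lemma 3.** *There are constants $0<\delta<\varepsilon\le 1/100$ such that, for every sufficiently large prime $P$, some line lift $B$ of $B_0$ is a frame with the following properties.*

**(A1)** *For $i\in\mathbb Z_3$, the angles of $\tau$ and $\ell_i(\tau)$ at $y_i(\tau)$ are at distance at least $2\varepsilon$.*

**(A2)** *Put $a_\pm=\pm\varepsilon/2$ and $a_0=1/2$. For $j=(i,e,u)$, the displacement of $(\tau,j)$ is within $\varepsilon/10$ of $a_e$ at $y_i(\tau)$, and within $\varepsilon/10$ of $u/5$ at $y_{i+1}(\tau)$.*

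**(A3)** *If a nonbacktracking path of length at most 12 in $\Lambda_y$ uses a non-rim edge, its ends have angular distance at least $\delta$.*

**(A4)** *Given distinct points $y,y'$ and arcs $I,I'$ of length $\delta/3$, more than $t^4+2$ lines have angle in $I$ at $y$ and in $I'$ at $y'$.*

*Proof.* Choose $\alpha$ uniformly at random. Let $\sigma_y$ be the voltage of the rim of $\Lambda_y$ in $B_0$. For a path $\pi$ in that graph, let $\lambda_\pi$ be its voltage minus the voltage of the forward rim path with the same ends. When $\sigma_y\ne0$, every lift of $\pi$ has displacement
$$\frac{\lambda_\pi\sigma_y^{-1}}P+O(1/P)\pmod 1, \tag{1}$$
where the inverse is taken in $\mathbb Z_P$.

By (F), a nonbacktracking path of length at most 12 is simple. If it uses a non-rim edge, then $\lambda_\pi$ and $\sigma_y$ are independent linear forms in $\alpha$. So (1) lies within $\eta$ of zero with probability at most $2\eta+o(1)$ as $P\to\infty$.

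For $y\neq y'$, the forms $\sigma_y$ and $\sigma_{y'}$ have different supports and are therefore independent. With probability $1-o(1)$, no such pair satisfies a relation $a\sigma_y+b\sigma_{y'}=0$ with $0<\max(|a|,|b|)\le\log P$. On this event all $\sigma_y$ are nonzero. Moreover, by Weyl's criterion, the sets
$$\bigl\{(x\sigma_y^{-1}/P,\ x\sigma_{y'}^{-1}/P):x\in\mathbb Z_P\bigr\}\subset(\mathbb R/\mathbb Z)^2 \tag{2}$$
have discrepancy $o(1)$, uniformly on the event.

Fix $\varepsilon$, depending only on $B_0$, so small that this event and (A1) hold together with probability at least $1/2$. Both depend only on the voltages with side indices. Condition on those voltages. By (1) and (2), each auxiliary voltage satisfies (A2) independently with probability $(\varepsilon/5)^2+o(1)$. So all the conditions considered so far hold with probability at least some $c>0$ independent of $P$.

Condition (A3) fails with probability $O(\delta)+o(1)$, which is less than $c$ for a small fixed $\delta$. Finally, the pairs of angles at $y,y'$ of the $P$ lifts of any one line form a translate of (2). This gives (A4) for large $P$. ∎

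Fix such a frame $B$ with $1/k<\delta/100$. Its graphs $\Lambda_y$ and $H_\ell$ have girth at least 50.

## 3. Long lines and a residually finite group

### 3.1 Lengthening the lines

Choose distinct primes $p_v>t$, one for each point $v$ of $B$, and let $N$ be their product. Number $J$ as $0,\dots,t-1$. In $H_\ell$, give the edge from $(\tau,j)$ to $y$ the voltage in $\mathbb Z_N$ that is $j$ modulo $p_y$ and $0$ modulo every other $p_v$.

The rim has nonzero voltage modulo every $p_v$. It therefore lifts to a single cycle through all $m=qN$ points of the cover. Number these points by $\mathbb Z_m$ along the rim, in the direction in which the kinds run $0,1,2,0,\dots$. We call this direction *forward*. The deck group acts by adding multiples of $q$.

For each vertex $(\tau,j)$ of $H_\ell$, choose one of its lifts. Represent the three neighbours of that lift by integers as follows.

**(L1)** If $j$ is a side index, use $x,x+1,z$, where $x,x+1$ are its rim neighbours and $x+m<z\le x+2m$.

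**(L2)** If $j=(i,e,u)$, represent the point of kind $i$ by some $z$, and the other two points by integers in $(z-m,z)$.

Put $d=2m$, so that every triple has diameter at most $d$. For a large multiple $L$ of $N$, let $H_\ell^L$ have point set $\mathbb Z_{qL}$. For each translate of a chosen triple by a multiple of $q$, add a vertex adjacent to its three points.

This graph is a $\mathbb Z_L$-cover of $H_\ell$ that factors through the preceding $\mathbb Z_N$-cover. Hence it is described by voltages $\varphi\in\mathbb Z_L$ such that, for each point $v$:

**(V)** *Modulo $p_v$, the $t$ edges of $H_\ell$ at $v$ have distinct voltages, and all other edges have voltage zero.*

The number $d$ does not depend on $L$.

### 3.2 The group

Form the 2-complex whose triangles are $\{y_i(\tau),\tau,\ell_j(\tau)\}$, for the tiles $\tau$ of $B$. Its vertex links are $\Lambda_y$ at points, $K_{3,t}$ at tiles and $H_\ell$ at lines.

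Make it a complex of groups $\mathcal O$ with group $\mathbb Z_L$ at each line and trivial groups elsewhere, so that the local development at $\ell$ is the cone on $H_\ell^L$. Its fundamental groupoid is generated by the edges and the groups at the lines. There is one relation for each triangle:
$$[y\tau]\,[\tau\ell]=[y\ell]\,\varphi(\tau,y,\ell). \tag{3}$$

Give every triangle the hyperbolic metric with angle $\pi/2$ at the tile and $\pi/5$ at the other two vertices. Every cycle in a link of a local development then has length at least $2\pi$. By the developability theorem for nonpositively curved complexes of groups [2, III.$\mathcal C$.4.17], the group $\Gamma=\pi_1\mathcal O$ acts properly and cocompactly on a CAT($-1$) complex $\widetilde X$ with quotient $\mathcal O$. The links of $\widetilde X$ are the graphs $\Lambda_y$, $K_{3,t}$ and $H_\ell^L$.

We use the following theorem of Wise [15]. See the appendix of [1] for the version allowing torsion, and [8] for residual finiteness of virtually special groups.

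**Hierarchy theorem.** *Let $\mathcal{QVH}$ be the smallest class of hyperbolic groups that contains the trivial group and is closed under passing to finite-index overgroups, and under amalgams and HNN extensions that are hyperbolic and have finitely generated, quasi-isometrically embedded edge group. Every group in $\mathcal{QVH}$ is virtually special, and hence residually finite.*

**Lemma 4.** *The group $\Gamma$ is residually finite.*

*Proof.* List the points as $v_1,\dots,v_q$, with primes $p_1,\dots,p_q$. Put $C_r=p_{r+1}\cdots p_q\,\mathbb Z_L$. By (V), the voltages of edges at $v_1,\dots,v_r$ lie in $C_r$. Thus (3) defines a complex of groups $\mathcal O_r$ on the subcomplex spanned by the tiles, the lines and $v_1,\dots,v_r$, with group $C_r$ at each line.

The link condition still holds. So $\Gamma_r=\pi_1\mathcal O_r$ acts properly and cocompactly on a CAT($-1$) complex $\widetilde X_r$, and is hyperbolic. We have $\Gamma_q=\Gamma$. The group $\Gamma_0$ is finitely generated and virtually free, so it lies in $\mathcal{QVH}$.

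Let $v=v_r$. Let $E$ be the fundamental group of the graph of groups on $\Lambda_v$ with $C_{r-1}$ at each line and trivial groups elsewhere. Let $F$ be the fundamental group of the star formed by the edges $[v\ell]$, with $C_r$ at each leaf. Both groups are finitely generated and virtually free.

Inclusion gives a map $E\to\Gamma_{r-1}$. Sending every tile to $v$, and $[\tau\ell]$ to $[v\ell]\varphi(\tau,v,\ell)$, gives a map $E\to F$. The relations (3) at $v$ present $\Gamma_r$ as the fundamental group of the double mapping cylinder of these maps. Thus $\Gamma_r$ is the pushout of $\Gamma_{r-1}\leftarrow E\to F$.

We claim that the Bass–Serre tree of $E$ maps locally isometrically to $\widetilde X_r$. At a tile, two edges leading to lines make angle $\pi$. At a line $\ell$, the directions of the tree are the link vertices $(\tau,c)$, where $\tau$ is incident with both $v$ and $\ell$, and $c\in C_{r-1}$. Such a vertex is adjacent to the lift $(v,c+\varphi(\tau,v,\ell))$ of $v$. By (V), different directions give different lifts of $v$. Different lifts are at least 50 edges apart, by the girth of $H_\ell$. So the directions are at least 48 edges apart, and their angular distance exceeds $\pi$. This proves the claim.

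The tree therefore embeds isometrically [2, II.4.14]. Since $E$ acts on it cocompactly with trivial edge stabilizers, $E\to\Gamma_r$ is injective and a quasi-isometric embedding. This map factors through both $\Gamma_{r-1}$ and $F$, so $E$ injects into both. Hence $\Gamma_r=\Gamma_{r-1}*_EF$, and $\Gamma_r\in\mathcal{QVH}$ by induction. ∎

## 4. The triangulation

### 4.1 Choice of constants

We need an isoperimetric estimate. Its proof adapts the averaging argument of Coulhon and Saloff-Coste [3].

**Lemma 5.** *Given $k,q,\beta$, there are integers $\rho,C_0$ with the following property. Let $M$ be a finite connected graph of maximum degree at most $2k$, with a group of automorphisms acting freely on the vertices with $q$ orbits. Suppose every ball of radius $\rho$ has at least $2^\rho$ vertices. If at most $\beta$ vertices of a set $R$ have a neighbour outside $R$, then $R$ or its complement has at most $C_0$ vertices.*

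*Proof.* Call these at most $\beta$ vertices *boundary vertices*. Fix an orbit $W$. Every vertex is within distance $q$ of $W$, and balls of radius $q$ have at most $\kappa=(2k)^{q+1}$ vertices.

Let $U$ be the smaller of $W\cap R$ and $W\setminus R$, and put $a=|U|$. Each vertex on the corresponding side of the cut is within distance $q$ of $U$ or of a boundary vertex. That side therefore has at most $\kappa(a+\beta)$ vertices. It suffices to bound $a$, and we may assume $a\geq1$.

Fix $w\in W$. Let $r$ be least such that the ball of radius $r$ about $w$ contains $2a$ vertices of $W$. Choose geodesics from $w$ to $2a$ such vertices, and translate this family to start at each vertex of $U$. At least $a^2$ of the resulting paths end outside $U$, and so meet a boundary vertex. Each vertex lies on at most $2a(r+1)$ of the paths. Hence $a\le2\beta(r+1)$.

By minimality of $r$, the ball of radius $r-1-q$ about $w$ has at most $2a\kappa$ vertices. Packing it with disjoint balls of radius $\rho$ centred along a geodesic gives
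$$\Bigl(\frac{r-q}{2\rho+1}-1\Bigr)2^\rho\le 2a\kappa\le4\beta\kappa(r+1).$$
Choose $\rho$ with $2^\rho/(2\rho+1)>8\beta\kappa$. The inequality then bounds $r$, and hence $a$. ∎

Apply Lemma 5 with $\beta=12kdt$, and put
$$C=C_0+\beta,\qquad \Delta=3(C+k+2)d,\qquad D=4k+4\rho+10.$$
None of these constants depends on $L$. Now take $L$ to be a multiple of $N$ that is sufficiently large in terms of them.

Only finitely many conjugacy classes of $\Gamma$ contain an element moving some vertex of $\widetilde X$ by at most $D$ edges. By Lemma 4, some normal subgroup $\Gamma'$ of finite index avoids all the nontrivial ones. The group $\Gamma$ is infinite, since it contains the groups $E$ above, so we may also require the index to exceed $L$.

Put $X=\widetilde X/\Gamma'$. This is a finite connected simplicial complex with the same links as $\widetilde X$. Its closed edge paths of length at most $D$ lift to closed paths.

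From now on, *points*, *lines* and *tiles* are vertices of $X$ unless stated otherwise. The image of a point in $B$ is its *type*, and the image of a line is its *hub*. Every point lies on, meaning is adjacent to, exactly one line of each of the $k$ hubs. Every hub has $[\Gamma:\Gamma']/L\geq2$ lines. Angles at a point are inherited from its type.

Let $M$ be the graph on the points in which two points are adjacent if they lie in a common tile. It is connected, and $\Gamma/\Gamma'$ acts freely on its vertices with $q$ orbits.

**Lemma 6.** *Two tiles share at most one point. Two distinct points lie on at most $t^4$ common lines. Balls of radius $\rho$ in $M$ have at least $2^\rho$ vertices.*

*Proof.* By the choice of $D$, we may work in $\widetilde X$. There, local geodesics are geodesics, and geodesics are unique. A point–tile–point path is geodesic, which proves the first claim.

Suppose the lines $\ell,\ell'$ both contain $y$ and $y'$. If they were more than 4 apart in $\Lambda_y$, then $\ell y\ell'$ would be a geodesic. The path $\ell y'\ell'$ has the same length, contradicting uniqueness. Since $\Lambda_y$ is $t$-regular, at most $t^4$ lines lie within distance 4 of $\ell$.

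Finally, a path alternating between points and tiles is geodesic if consecutive tiles are at least 6 apart in the link of their common point. Every such path ending at a point can be extended to a further point in at least two ways. ∎

### 4.2 An intermediate surface

Define a complex $\Sigma$ whose vertices are the points and lines. Each tile $\tau$ contributes four triangles:

- the triangle on its three points, which we also call $\tau$;
- the three *spokes* $\{\ell_i(\tau),y_{i+1}(\tau),y_{i+2}(\tau)\}$, for $i\in\mathbb Z_3$.

By Lemma 6 and the connectedness of the rims, $\Sigma$ is a triangulated closed connected surface. It is orientable: orient each tile as $(y_0,y_1,y_2)$, and each spoke oppositely along the shared edge.

Number the points of a line $\ell$ in the forward direction. Write $s_x=\{\ell,x,x+1\}$ for its spokes, and $\tau_x$ for the tile across the edge $\{x,x+1\}$. By (L1), the third point of $\tau_x$ also lies on $\ell$, at a position $z$ with $x+m<z\le x+d$. We call it the *apex* of $\tau_x$.

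### 4.3 Merging the lines of each hub

Choose one spoke on each line, called its *gate*, so that the points of distinct gates are more than $\Delta$ apart in $M$. To see that this is possible, note that each line has $qL$ spokes, while the number of spokes too close to a given spoke is bounded independently of $L$. A graph of maximum degree $f$ whose vertices are partitioned into classes of size at least $2f$ has an independent transversal [9].

Let $\ell^1,\dots,\ell^w$ be the lines of a hub $h$. Write their gates as $\{\ell^r,a_r,b_r\}$, with $b_r$ following $a_r$. Remove these gates and identify $\ell^1,\dots,\ell^w$ to a single vertex $h$. Add a new vertex $o_h$ and, for $r$ modulo $w$, add

- the *gate triangle* $\{o_h,a_r,b_r\}$;
- the two *junction triangles* $\{h,a_r,b_{r+1}\}$ and $\{o_h,a_r,b_{r+1}\}$.

Doing this for every hub produces $T$.

The complex $T$ is simplicial, because each point lies on just one line of each hub and the gates are far apart. Its links are cycles:

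- The link of $h$ runs forward from $b_1$ to $a_1$, then from $b_2$ to $a_2$, and so on.
- The link of $o_h$ is $b_1a_1b_2a_2\cdots$.
- At a point of a gate, that gate is replaced by three consecutive triangles.

Orient the gate triangles and the junction triangles at $h$ like the spokes, and the junction triangles at $o_h$ oppositely. This shows that $T$ is a closed connected orientable surface.

If there are $n$ points, then $T$ has $n+2k$ vertices and at least $2kn$ edges. Hence $\chi(T)\le n+2k-2kn/3$. Since $n\geq qL$, the genus tends to infinity with $L$.

## 5. Unpinched colourings

Fix an unpinched colouring of $T$. Colour $\Sigma$ by giving each gate the colour of its gate triangle and keeping all other colours. The cyclic sequence of colours at a point of $\Sigma$ is a subsequence of its sequence in $T$. So the red triangles at each point of $\Sigma$ form an interval.

At a point $y$, give each tile its angle, and give each spoke the angle of its line. The red interval sweeps out a closed arc of angles, the *red arc*. Every triangle whose angle is in the interior of this arc is red. The length of the arc is the *red width* of $y$; it is 0 if no triangle is red and 1 if all are. Define the blue arc and blue width similarly. The two widths sum to at least $1-1/k$.

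**Lemma 7.** *After exchanging the colours if necessary, at most $C$ points have red width at least $\varepsilon$.*

*Proof.* For a point $y$ at position $x$ on $\ell$, give the pair $(y,\ell)$ the colour of $s_x$. If $s_x$ is the gate, use $s_{x-1}$ instead. These colours change at most twice around the link of a hub in $T$. Going cyclically around each of that hub's lines, they therefore change at most four times in total.

Call a tile *bad* if, for one of its $t$ lines $\ell$, the pairs $(y,\ell)$ at its three points do not all have the same colour. Those points lie within distance $d$ along $\ell$, and each pair $(y,\ell)$ belongs to $t$ tiles. So there are at most $4kdt$ bad tiles, and they contain at most $\beta$ points.

Call a point *split* if both its widths are at least $\varepsilon$. We make two observations.

*Every split point lies in a bad tile.* Let $y$ be split, of kind $i$. Choose a tile $\tau$ at $y$ whose angle is within $1/k$ of a transition between the two arcs. By (A2), its lines with indices $(i,+,u)$ all have one colour at $y$, and those with indices $(i,-,u)$ all have the other. At $y_{i+1}(\tau)$, the lines with indices
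$$(i,+,1),\quad(i,-,2),\quad(i,+,3),\quad(i,-,4)$$
occur in this cyclic order. If $\tau$ were not bad, their colours there would alternate, which is impossible.

*Two nonsplit points of a tile that is not bad have the same majority colour.* Write the points as $y_i(\tau)$ and $y_{i+1}(\tau)$. Their minority arcs have length less than $\varepsilon$. By (A2), for some $e\in\{+,0\}$ all four lines with indices $(i,e,u)$ avoid the minority arc at $y_i(\tau)$. At most one of them lies in the minority arc at $y_{i+1}(\tau)$. Some line therefore has the majority colour at both points, so these colours agree.

Let $R$ be the set of points with red width at least $\varepsilon$. By the two observations, every point of $R$ with an $M$-neighbour outside $R$ lies in a bad tile. By Lemma 5, $R$ or its complement has at most $C_0$ points. In the first case we are done. In the second case, every point with blue width at least $\varepsilon$ is split or lies outside $R$, so there are at most $C_0+\beta=C$ such points. ∎

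Fix the colours as in Lemma 7. We will show that every red component has genus zero. Call a point *wide* if its red width is at least $\delta$.

**Lemma 8.** *All wide points have the same type.*

*Proof.* Suppose $y$ and $y'$ are wide and have different types. In each of their red arcs, take the middle third of a subarc of length $\delta$. By (A4), more than $t^4+2$ hubs have their lines at $y$ and at $y'$ in these respective thirds.

Discard a hub if its lines at $y$ and $y'$ coincide. This removes at most $t^4$ hubs, by Lemma 6. Also discard it if the gate of its line at $y$ is within $(C+2)d$ positions of $y$, or if the same holds for $y'$. This removes at most two more, by the separation of gates. Let $h$ be a remaining hub.

The red interval around $h$ contains the spokes at both $y$ and $y'$. It therefore contains the whole forward interval from one of them, say $y$, to the other. Consequently the first $(C+2)d$ spokes forward from $y$, on its line $\ell$ of hub $h$, are all red.

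Let $x$ be the position of $y$ on $\ell$. The tile $\tau_x$ is red, because its angle at $y$ is within $1/k$ of the angle of $\ell$. Let $z$ be its apex. The red interval at $z$ contains $\tau_x$ and both spokes $s_{z-1},s_z$. By (A1), $z$ has red width at least $2\varepsilon$. This interval must also contain one of the two tiles $\tau_{z-1},\tau_z$ next to those spokes.

Repeat the argument with that red tile. Each repetition moves strictly forward by at most $d$ positions. We obtain $C+1$ distinct points of red width at least $2\varepsilon$, contradicting Lemma 7. ∎

**Lemma 9.** *Let $\tau_x$ be a tile along a line $\ell$, with apex $z$. If each of the points $x+1,\dots,z$ lies in a red spoke of $\ell$, then $\tau_x$ is blue.*

*Proof.* Suppose $\tau_x$ is red, and let $i$ be the kind of $z$. By (A1), the red arc at $z$ contains an arc of length $2\varepsilon$ with one end at the angle of $\ell$. In particular, $z$ is wide.

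Consider the two tiles $\tau^\pm$ containing $z$ for which $\ell_{(i,\pm,1)}(\tau^\pm)=\ell$. By (A2), their angles at $z$ lie on opposite sides of the angle of $\ell$, at distances between $0.4\varepsilon$ and $0.6\varepsilon$. So one of them, say $\tau$, is red.

By (L2), the point $y=y_{i+1}(\tau)$ has position in $(z-m,z)$ on $\ell$. Since $z-m>x$, it lies in a red spoke of $\ell$. By (A2), that spoke and $\tau$ are at angular distance at least $1/5-\varepsilon/10$ at $y$. Thus $y$ is wide. But $y$ and $z$ have different kinds, and hence different types. This contradicts Lemma 8. ∎

Pull back colours and wide points to $\widetilde X$. Let $\widetilde A$ be the graph formed by its tile–line edges.

**Lemma 10.** *Every cycle $c$ of $\widetilde A$ whose tiles are all red lies in $\Lambda_y$ for some point $y$.*

*Proof.* Let $Z\subset\widetilde X$ be the union of $c$ and the closed stars of all wide points. We first show that every closed walk in $Z\cap\widetilde A$ is null-homotopic in $Z$.

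Suppose not. Among all counterexamples and all their simplicial disc diagrams in $\widetilde X$, choose one with the fewest triangles, and then with the shortest boundary. The diagram is reduced and has no spurs. Its point vertices are all interior.

Merge the triangles around each point vertex into a single face. The boundary of such a face maps to a closed nonbacktracking walk in some $\Lambda_y$, so it has length at least 50. In the merged diagram, an interior line vertex has degree at least 25, by the girth of its link. Since tiles and lines alternate, every interior arc has at most two edges. Here an arc is a maximal path whose inner vertices have degree two.

The diagram thus satisfies the small cancellation condition $C(6)$. By Greendlinger's lemma [11, Theorem 9.4], some face has boundary consisting of a subpath $Q$ of the diagram's boundary and at most three interior arcs. Let $y$ be the point of this face.

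If $y$ is wide, removing the face changes the boundary by a homotopy in $Z$ and gives a smaller counterexample. So $y$ is not wide.

Each tile on $Q$ is red or contains a wide point. Two consecutive tiles on $Q$ cannot both contain wide points. Indeed, their images in $B_0$ would be distinct tiles, each containing both the type of $y$ and the common type of the wide points. These two types differ, because distinct points of a tile have different kinds. This contradicts (F).

So at least one of any two consecutive tiles on $Q$ is red. The rest of the face boundary has at most six edges. The red tiles therefore divide the face boundary into paths of length at most 12. Since $y$ is not wide, the ends of each path have angular distance less than $\delta$ at $y$. By (A3), all these paths lie in the rim. The nonbacktracking boundary then goes around the entire rim, meeting a red tile at least every 12 steps. This makes $y$ wide, a contradiction.

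It follows that $c$ is null-homologous in $Z$. Modulo 2, it is therefore a sum of even subgraphs of the graphs $\Lambda_y$ with $y$ wide. By Lemma 8 no tile contains two wide points, so these graphs are edge-disjoint. Since $c$ is a single cycle, it lies in one of them. ∎

Associate with each spoke $s_x$ of $\ell$ the edge $\tau_x\ell$ of $X$. Call this edge *active* if $s_x$ and $\tau_x$ are red and, when $s_x$ is the gate, $s_{x-1}$ is red too.

**Lemma 11.** *Every cycle of at most $D$ active edges is the rim of some $\Lambda_y$.*

*Proof.* The cycle lifts to $\widetilde X$, so by Lemma 10 it lies in some $\Lambda_y$. It uses only side indices. If it is not the rim, it contains an edge $\tau_x\ell$ for which $y$ is the apex $z$ of $\tau_x$. Its other edge at $\ell$ is then $\tau_{x'}\ell$ with $x'\in\{z-1,z\}$.

The colouring is unpinched at the hub of $\ell$. So the red nongate spokes of $\ell$ are cyclically consecutive when the gate is ignored. Both edges are active, so one of the two forward intervals, from $s_x$ to $s_{x'}$ or from $s_{x'}$ to $s_x$, is red except possibly for a gate in its interior.

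In the first case, Lemma 9 makes $\tau_x$ blue. In the second case, the interval has length greater than $d$, and Lemma 9 makes $\tau_{x'}$ blue. Both are contradictions. ∎

## 6. The red surface has genus zero

Draw a graph $\Omega$ in $T$. Its vertices are the centres of the tiles and the vertices $h$ and $o_h$. It has one edge crossing each edge of $T$ that joins two points. There are three sorts of edge:

- a *spoke edge* joins a tile to a hub $h$;
- a *gate edge* joins a tile to $o_h$;
- a *junction edge* joins $h$ to $o_h$.

The faces of $\Omega$ are discs, one around each point. We identify spoke edges and gate edges with the corresponding edges $\tau_x\ell$ of $X$.

Let $\Omega_{\rm red}$ consist of the spoke and gate edges whose two triangles are red, together with the junction edges whose triangle at $h$ is red. Every closed curve in the red surface is homotopic in $T$ to a closed walk in $\Omega_{\rm red}$. To see this, push the curve off the vertices of $T$, and then push each passage through a fan at $h$ or $o_h$ onto the centre of that fan.

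A surface of positive genus contains two closed curves crossing once. It therefore suffices to show that the mod 2 intersection form of $T$ vanishes on the cycle space of $\Omega_{\rm red}$. Call an element of this space *null* if it is orthogonal to the whole space. Face boundaries are null.

**Step 1. Cycles made of junction edges are null.**

Call a line *full* if all its nongate spokes are red. By Lemma 9, all tiles $\tau_x$ along a full line are blue. The cycle of $T$ through the points of that line is therefore disjoint from $\Omega_{\rm red}$.

The red junction triangles at a hub are consecutive among its junction triangles, with full lines between them. The two junction edges on either side of such a line form a cycle homotopic to the cycle through its points. These two-edge cycles are thus null, and they span all cycles made of junction edges.

**Step 2. Splitting the hubs.**

Let $\overline\Omega$ be obtained from $\Omega_{\rm red}$ by collapsing all junction edges. By Step 1, a cycle of $\Omega_{\rm red}$ is determined, up to a null cycle, by its image in $\overline\Omega$.

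If all triangles at $h$ are red, all its lines are full. Then $h$ and $o_h$ meet only junction edges of $\Omega_{\rm red}$, and we may ignore them.

For any other hub, read its red interval forward. Its *first run* consists of the spokes before its first junction triangle. Its *last run* consists of the spokes after its last junction triangle. If it contains no junction triangle, take the whole interval as the last run and let the first run be empty.

Each run lies in one line, and a nonempty first run ends just before a gate. All lines between the two runs are full. By Lemma 9:

$(*)$ *Every spoke edge of $\Omega_{\rm red}$ passes through one of the last $d$ spokes of a first or last run.*

Define a graph $\Omega_0$ whose vertices are the red tiles, a vertex $h^+$ for each hub, and a vertex $\ell^-$ for each line. Its edges are the spoke and gate edges of $\Omega_{\rm red}$. Each keeps its tile end, and its other end is attached as follows:

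- edges through the last run of $h$ go to $h^+$;
- the gate edge of $\ell$, and edges through a first run lying in $\ell$, go to $\ell^-$.

Up to isolated vertices, we recover $\overline\Omega$ from $\Omega_0$ by two identifications. First identify all the vertices $\ell^-$ of each hub $h$. Then identify the resulting vertex with $h^+$ if $h$ has a red junction triangle.

**Step 3. Every cycle $c$ of $\Omega_0$ comes from a face boundary in $\Omega_{\rm red}$.**

A vertex $\ell^-$ on $c$ has at most one gate edge, so it must meet a first-run edge. There is at most one such vertex per hub. If its gate edge is present, that edge is active, since the first run ends just before the gate. Hence $c$ consists of at most $4k$ active edges. In $X$ these edges form an even subgraph, so by Lemma 11 they form an edge-disjoint union of rims.

At each of its lines, a rim uses the edges of two consecutive spokes. These edges have the same non-tile end in $\Omega_0$, unless one is a gate edge and the other belongs to a last run.

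That exception cannot occur. If $c$ contains the gate edge at $\ell^-$, it contains exactly one other edge there, which is a first-run edge. The rim through this first-run edge must continue through another edge at $\ell^-$, and hence through the gate edge.

Each of the rims is therefore a cycle of $\Omega_0$. So $c$ is the rim of a single $\Lambda_y$. If $c$ contains no gate edge, it is the boundary of the face of $\Omega$ around $y$.

Otherwise $y$ is the last point of a first run. It cannot be the other point of that gate, because the run would then fill its whole line, and a full line has no red tiles. In this case the face boundary around $y$ consists of $c$ and the junction edge just after the run. That edge belongs to $\Omega_{\rm red}$, as required.

**Step 4. Each component of $\Omega_0$ contains at most one vertex $\ell^-$.**

Otherwise take a shortest path between two such vertices. Its inner vertices are tiles and at most $k$ vertices $h^+$.

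The two spokes used at a tile share a point. By $(*)$, the two spokes used at a vertex $h^+$ are within distance $d$ in $M$. Also by $(*)$, the spoke used at each end is within distance $d$ of the corresponding gate. Two distinct gates would thus be within distance $(k+2)d<\Delta$, a contradiction.

**Step 5. Conclusion.**

Form a directed graph $\Phi$ whose vertices are the components of $\Omega_0$ and the vertices $o_h$. For each line $\ell$ of a hub $h$, draw an edge from the component of $\ell^-$ to $o_h$. If $h$ has a red junction triangle, also draw an edge from $o_h$ to the component of $h^+$.

These edges record the identifications in Step 2. So the cycle space of the undirected graph underlying $\Phi$ is the cycle space of $\overline\Omega$ modulo that of $\Omega_0$.

By Step 4, every vertex of $\Phi$ has outdegree at most one. Each connected component of $\Phi$ therefore has cycle rank at most one. By Steps 1 and 3, the cycle space of each component of $\Omega_{\rm red}$ has dimension at most one modulo null cycles.

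Since $T$ is orientable, every cycle has zero intersection with itself. Cycles in different components of $\Omega_{\rm red}$ are disjoint. The intersection form therefore vanishes on the whole cycle space of $\Omega_{\rm red}$, and every red component has genus zero. This proves Theorem 2, and with it Theorem 1. ∎

## 7. Remarks

In the language of [5], the cubic map dual to $T$ has large genus, yet every ring of faces whose break disconnects it merely cuts off a disc.

Together with [16], Theorem 1 shows that the least face-width forcing a splitting cycle on all orientable surfaces of genus at least 2 is 4, 5 or 6. Our examples are extremely large, and we give no explicit bound on the smallest genus of a counterexample. We also do not decide whether nonorientable counterexamples exist.

## References

1. I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, *Doc. Math.* 18 (2013), 1045–1087.
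2. M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
3. T. Coulhon and L. Saloff-Coste, Isopérimétrie pour les groupes et les variétés, *Rev. Mat. Iberoamericana* 9 (1993), 293–314.
4. V. Despré and F. Lazarus, Some triangulated surfaces without balanced splitting, arXiv:1509.00269.
5. J.-F. Dufourd, Discrete Jordan curve theorem: a proof formalized in Coq with hypermaps, *STACS 2008*, 253–264.
6. M. N. Ellingham and X. Zha, Separating cycles in doubly toroidal embeddings, *Graphs Combin.* 19 (2003), 161–175.
7. J. L. Gross and T. W. Tucker, *Topological Graph Theory*, Wiley, 1987.
8. F. Haglund and D. T. Wise, Special cube complexes, *Geom. Funct. Anal.* 17 (2008), 1551–1620.
9. P. E. Haxell, A note on vertex list colouring, *Combin. Probab. Comput.* 10 (2001), 345–347.
10. D. L. G. Jennings, *Separating Cycles in Triangulations of the Double Torus*, Ph.D. thesis, Vanderbilt University, 2003.
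11. J. P. McCammond and D. T. Wise, Fans and ladders in small cancellation theory, *Proc. London Math. Soc.* 84 (2002), 599–644.
12. B. Mohar and C. Thomassen, *Graphs on Surfaces*, Johns Hopkins University Press, 2001.
13. N. Robertson and R. Thomas, On the orientable genus of graphs embedded in the Klein bottle, *J. Graph Theory* 15 (1991), 407–419.
14. T. Sulanke, Irreducible triangulations of low genus surfaces, arXiv:math/0606690.
15. D. T. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Annals of Mathematics Studies 209, Princeton University Press, 2021.
16. X. Zha and Y. Zhao, On non-null separating circuits in embedded graphs, in *Graph Structure Theory*, Contemp. Math. 147 (1993), 349–362.
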